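\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\QK}{QK}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Quantum = classical for flag manifolds]{Quantum K theory of flag manifolds, `quantum = classical', and Schur bundles}
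\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a `quantum = classical' formula for every partial flag manifold of type A, in every degree, in torus equivariant K theory. Each K-theoretic Gromov--Witten invariant of Schubert classes, with three or more fixed marked points, is recovered from one classical Euler characteristic on a larger flag manifold, involving three Schubert classes and a line bundle. In cohomology, every quantum Schubert structure constant is, up to an explicit sign, the value of a single classical equivariant structure constant at a vector of zeros and ones. Unlike its Grassmannian prototype, the formula does not preserve positivity. The proof also identifies the invariants of Kapranov's Schur bundles with correlators of Wilson lines.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The quantum K ring of the Grassmannian $\Gr(k;n)$ is accessible because its K-theoretic Gromov--Witten (KGW) invariants are classical. To Schubert classes $\cO_u,\cO_v,\cO_w$ and a degree $d$ one attaches Schubert classes on a two-step flag manifold such that
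\begin{equation}\label{E:BM}
\langle \cO_u,\cO_v,\cO_w\rangle_d=\chi\bigl(\Fl(k-d,k+d;n),\ \cO_{u'}\cdot\cO_{v'}\cdot\cO_{w'}\bigr).
\end{equation}
This is due to Buch, Kresch and Tamvakis \cite{BKT} in cohomology, and to Buch and Mihalcea \cite{BM} in equivariant K theory. It is the geometric input from which Gu, Mihalcea, Sharpe and Zou \cite{GMSZ} derive the Whitney and Coulomb branch presentations of $\QK_T(\Gr(k;n))$. The proof of \eqref{E:BM} replaces a curve by its kernel and its span. For a curve in a flag manifold the kernels and spans no longer form a flag, and the argument stops. Our goal is a formula of this kind for all flag manifolds of type A.

Let $V=\C^n$, let $X=\Fl(n_1,\dots,n_r;V)$, and let $T$ be the diagonal torus. For $s\ge3$ and $d=(d_1,\dots,d_r)$, denote by $\langle\,\cdots\rangle_d\in\K_T(pt)$ the genus zero KGW invariant with $s$ marked points in fixed general position. For $s=3$ these are the invariants which define $\QK_T(X)$. Set
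\[
m=\max_i d_i,\qquad N=5n(2m+s+1),
\]
and write $\K_{T\times\C^*}(pt)=\K_T(pt)[z^{\pm1}]$.

In \S\ref{sec:data} we write down a partial flag manifold $\widehat Y$ of $\C^N$ with a diagonal action of $T\times\C^*$, a Schubert class $\cO_\sv$, an opposite Schubert class $\cO^\sw$, a line bundle $\widehat L$, and an integer $\nu$. These depend only on $X,d,s$. We index Schubert classes by words. To words $u_1,\dots,u_s$ for $X$ we attach a word $\su$ for $\widehat Y$, by relabeling their letters and inserting them into a fixed word. Our main result is the following.

\begin{thm}\label{thm:K}
There is a polynomial $P(z)\in\K_T(pt)[z]$ such that
\[
\chi\bigl(\widehat Y,\ \cO_\su\cdot\cO_\sv\cdot\cO^\sw\cdot\widehat L\bigr)
=(-1)^\nu\,\lambda_{-z}(\End V)^{s(3m+1)}\,P(z)
\]
in $\K_{T\times\C^*}(pt)$, and $P(1)=\langle\cO_{u_1},\dots,\cO_{u_s}\rangle_d$.
\end{thm}

In cohomology the line bundle disappears and the left hand side becomes a structure constant. Let $c_{\su,\sv}^\sw(y_1,\dots,y_N)$ be the coefficient of $[\Omega_\sw]$ in the product $[\Omega_\su]\cdot[\Omega_\sv]$ of Schubert classes in $H^*_{(\C^*)^N}(\widehat Y)$. Equivalently, it is a structure constant for double Schubert polynomials. Restriction to $T\times\C^*$ sends each $y_p$ to an expression $t_i+\epsilon_p\zeta$, where $\epsilon_p\in\{0,1\}$.

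\begin{thm}\label{thm:H}
The restriction of $c_{\su,\sv}^\sw$ to $T\times\C^*$ equals
\[
(-1)^\nu\prod_{i,j=1}^n(\zeta+t_i-t_j)^{s(3m+1)}\cdot p(\zeta),
\]
where $p(\zeta)\in H^*_T(pt)[\zeta]$ and $p(0)$ is the equivariant Gromov--Witten invariant $\langle[\Omega_{u_1}],\dots,[\Omega_{u_s}]\rangle_d$. If the codimensions of the $\Omega_{u_k}$ add up to $\dim X+\int_dc_1(X)$, then
\begin{equation}\label{E:01}
\langle[\Omega_{u_1}],\dots,[\Omega_{u_s}]\rangle_d=(-1)^\nu\,c_{\su,\sv}^\sw(\epsilon_1,\dots,\epsilon_N).
\end{equation}
\end{thm}

Thus any formula for multiplying double Schubert polynomials specializes to one for the quantum Schubert structure constants of all type A flag manifolds. By Peterson's theorem \cite{LS}, these include the structure constants of $k$-Schur functions.

We know of no earlier statement of this form for arbitrary classes and degrees. The identity \eqref{E:BM} extends to cominuscule spaces \cite{BM,CP}. For flag manifolds, Coskun \cite{Cos} obtained classical formulas in special degrees. Leung and Li \cite{LL} did so when one of the three classes is pulled back from a Grassmannian, and their reduction was made equivariant in \cite{HL,Sam}. The `quantum = affine' theorems \cite{LS,Kato} cover all classes, but they concern the Pontryagin product of the affine Grassmannian, not an intersection product.

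Our theorems fall short of \eqref{E:BM} in an important respect. They do not come from a bijection between curves and flags, and they need the auxiliary torus $\C^*$. The sequence $(\epsilon_p)$ is not monotone, so Graham's positivity theorem \cite{Gra} does not apply to \eqref{E:01}, and we obtain no positive rule. We do not know whether there is a similar formula in terms of \emph{non-equivariant} structure constants, to which Lam's recent rule \cite{Lam} would apply.

The proof has three steps. First, we add evaluation maps to the hyperquot scheme $Q_d$, whose use in quantum cohomology goes back to Bertram and Ciocan-Fontanine \cite{Ber,CF}. Together with Str\o mme's embedding \cite{Str}, this writes a KGW invariant as the integral of a \emph{ratio} of Euler classes on a product of flag manifolds. Second, we trade the denominator for an Euler class of maps going in the opposite direction, and we recognize the result as a product of five Schubert classes. Third, we show that the Euler characteristic of any product of Schubert classes equals that of a product of three. The second step is modeled on the familiar replacement of a relation in a quiver by a reversed arrow. Division by an explicit product also occurs in the ratio formula for quiver polynomials \cite{KMS}.

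The first step has a consequence for Schur bundles. Let $\cS_1\subset\dots\subset\cS_r$ be the tautological flag on $X$, and let $E_i$ be the restriction of the $i$th universal subsheaf to $Q_d\times\{pt\}\subset Q_d\times\bP^1$. Call a sequence of partitions $\lambda=(\lambda^1,\dots,\lambda^r)$ \emph{admissible} if each $\lambda^i$ fits in the $n_i\times(n_{i+1}-n_i)$ rectangle, where $n_{r+1}=n$. Set $\fS_\lambda(\cS)=\bigotimes_i\fS_{\lambda^i}(\cS_i)$, and define the Wilson line $\fS_\lambda(E)$ in the same way.

\begin{thm}\label{thm:schur}
For admissible $\lambda_{(1)},\dots,\lambda_{(s)}$,
\[
\bigl\langle\fS_{\lambda_{(1)}}(\cS),\dots,\fS_{\lambda_{(s)}}(\cS)\bigr\rangle_d
=\chi\bigl(Q_d,\ \fS_{\lambda_{(1)}}(E)\cdots\fS_{\lambda_{(s)}}(E)\bigr).
\]
If $\lambda,\mu$ are admissible and $\lambda^i_1+\mu^i_1\le n_{i+1}-n_i$ for all $i$, then
$\fS_\lambda(\cS)\star\fS_\mu(\cS)=\fS_\lambda(\cS)\cdot\fS_\mu(\cS)$ in $\QK_T(X)$.
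\end{thm}

For Grassmannians, the comparison of KGW invariants with Quot schemes is due to Sinha and Zhang \cite{SZ}. For flag manifolds, the corresponding gauge theory computations appear in \cite{CGK,DKZ}.

\section{Preliminaries on equivariant K theory}\label{sec:prelim}

We work over $\C$ and refer to \cite{CG} for background. Let a torus $\bT$ act on a smooth projective variety $Y$. For an equivariant vector bundle $F$, set $\lambda_y(F)=\sum_iy^i[\wedge^iF]$ and $e(F)=\lambda_{-1}(F^*)$. These depend only on the class of $F$ in $\K_\bT(Y)$, they are multiplicative in direct sums, and
\begin{equation}\label{E:dual}
e(F)\cdot\det F=(-1)^{\rk F}e(F^*).
\end{equation}
If an invariant section of $F$ has a zero scheme $Z$ of codimension $\rk F$, then $[\cO_Z]=e(F)$, by the Koszul resolution.

We use the localization formula \cite{Tho} for a subtorus $S\subset\bT$:
\begin{equation}\label{E:loc}
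\chi(Y,a)=\sum_{Z\subset Y^S}\chi\bigl(Z,\ a|_Z/e(N_{Z/Y})\bigr).
\end{equation}
The sum is over connected components, and the equality holds in the fraction field of $\K_\bT(pt)$.

Finally, if $\pi:M'\to M$ is a resolution of a variety with rational singularities, then $R\pi_*\cO_{M'}=\cO_M$. Finite quotient singularities are rational, and so are the singularities of Schubert varieties \cite[\S3.4]{BK}.

\section{Equivariant K theory of flag manifolds}\label{sec:flags}

This section contains the classical part of the argument. The main results are Propositions \ref{prop:product} and \ref{prop:three}.

\subsection{Words and Schubert varieties}
Let $W$ be a vector space with an ordered basis $f_1,\dots,f_l$, and let $\omega=\omega_1\cdots\omega_l$ be a word in the positive integers. Let $x_\omega$ be the flag whose $j$th subspace is $\langle f_p:\omega_p\le j\rangle$. Let $Y$ be the manifold of all flags $U_1\subset U_2\subset\cdots$ in $W$ with the same dimensions; repetitions are allowed. We write $G_j=U_j/U_{j-1}$ for the tautological subquotients.

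The \emph{Schubert variety} $\Omega_\omega\subset Y$ is the closure of the orbit of $x_\omega$ under the upper triangular matrices. The \emph{opposite Schubert variety} $\Omega^\omega$ is defined using lower triangular matrices; it is the Schubert variety of the reversed word in the reversed basis. The classes of their structure sheaves are $\cO_\omega$ and $\cO^\omega$. Denote by $\omega^\downarrow$ and $\omega^\uparrow$ the weakly decreasing and weakly increasing rearrangements of $\omega$. Then $\Omega_{\omega^\downarrow}=Y$. Throughout this section, $\bT$ is any torus which acts diagonally on $W$.

\subsection{Split flags}
Partition the basis, so that $W=\bigoplus_{x\in I}W_x$. A flag is \emph{split} if $U_j=\bigoplus_x(U_j\cap W_x)$ for all $j$. The split flags are the fixed points of the torus $(\C^*)^I$ which scales the summands. Fix a connected component $Z$ of this locus. It is specified by the numbers $\dim(U_j\cap W_x)$, and it is a product of flag manifolds of the $W_x$.

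For $x,y\in I$, let $\cN_{xy}$ be the bundle on $Z$ obtained by dividing $\Hom(W_x,W_y)$ by the maps which send $U_j\cap W_x$ into $U_j\cap W_y$ for all $j$. Put $e_{xy}=e(\cN_{xy})$. Then
\begin{equation}\label{E:N}
TY|_Z=\bigoplus_{x,y}\cN_{xy},\qquad N_{Z/Y}=\bigoplus_{x\ne y}\cN_{xy},\qquad
[\cN_{xy}]=\sum_{j<j'}[\Hom(\gr_jW_x,\gr_{j'}W_y)].
\end{equation}

We consider Schubert varieties for various orderings of the basis. Let $I=I_1\sqcup\dots\sqcup I_h$ be an ordered partition, and put $W_{I_k}=\bigoplus_{x\in I_k}W_x$. Say that $\Omega_\omega$ is \emph{adapted} to $Z$, with blocks $I_1|\cdots|I_h$, if:
\begin{itemize}
\item its ordered basis lists the basis of $W_{I_1}$ first, then that of $W_{I_2}$, and so on;
\item in the corresponding factorization $\omega=\omega^1\cdots\omega^h$, the word $\omega^k$ indexes a Schubert variety in the manifold $Y_k$ of flags in $W_{I_k}$ with the dimensions prescribed by $Z$.
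\end{itemize}
Write $x\prec y$ if the block of $x$ comes strictly before that of $y$. Let $\xi_\omega\in\K_\bT(Z)$ be the restriction of $\cO_{\omega^1}\boxtimes\dots\boxtimes\cO_{\omega^h}$ to $Z\subset Y_1\times\dots\times Y_h$. Note that $\xi_\omega=1$ if every $\omega^k$ is weakly decreasing. The next lemma is a form of a standard calculation; compare \cite{BS}.

\begin{lemma}\label{lemma:restrict}
Let $\Omega_\omega$ be adapted to $Z$.

(a) $\cO_\omega|_Z=\xi_\omega\cdot\prod_{x\prec y}e_{xy}$.

(b) For all $j,k$, the dimension of $U_j\cap(W_{I_1}\oplus\dots\oplus W_{I_k})$ at any point of $\Omega_\omega$ is at least its value on $Z$.
\end{lemma}

\begin{proof}
Let $H$ be the parabolic subgroup which preserves the partial sums $W_{I_1}\oplus\dots\oplus W_{I_k}$, and let $O=H\cdot x_\omega$. Then $Z\subset O$ and $\Omega_\omega\subset\overline O$. This gives (b), by semicontinuity.

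Passing to the associated graded defines a smooth morphism $\rho:O\to\prod_kY_k$. Its fibres are the orbits of the unipotent radical of $H$. The Borel orbit of $x_\omega$ is therefore the preimage of the product of the Borel orbits of the $x_{\omega^k}$, and $\Omega_\omega\cap O=\rho^{-1}(\prod_k\Omega_{\omega^k})$. On the open set $Y\setminus(\overline O\setminus O)$, in which $O$ is closed, $\cO_\omega$ is thus the push-forward of $\rho^*(\boxtimes_k\cO_{\omega^k})$. The self-intersection formula gives $\cO_\omega|_Z=\xi_\omega\cdot e(N_{O/Y}|_Z)$. The Lie algebra of $H$ is $\bigoplus_{x\not\prec y}\Hom(W_x,W_y)$, hence $N_{O/Y}|_Z=\bigoplus_{x\prec y}\cN_{xy}$.
\end{proof}

\begin{prop}\label{prop:product}
Consider finitely many Schubert varieties $\Omega_\omega$ adapted to $Z$, each with its own ordering and blocks. Let $\mu_{xy}$ be the number of them for which $x\prec y$. Assume that $\mu_{xy}\ge1$ for all $x\ne y$, and that every split flag which satisfies all the inequalities of Lemma \ref{lemma:restrict}(b) lies in $Z$. If $L$ is a tensor product of powers of the $\det G_j$, then
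\[
\chi\Bigl(Y,\ L\prod_\omega\cO_\omega\Bigr)=\chi\Bigl(Z,\ L\prod_\omega\xi_\omega\prod_{x\ne y}e_{xy}^{\mu_{xy}-1}\Bigr)\quad\in\K_\bT(pt).
\]
\end{prop}

\begin{proof}
All the classes are equivariant for $\bT\times(\C^*)^I$, so it suffices to prove the identity for this larger torus. Apply \eqref{E:loc} with $S=(\C^*)^I$. Every component of $Y^S$ other than $Z$ is disjoint from one of the $\Omega_\omega$, so it contributes zero. The contribution of $Z$ is given by Lemma \ref{lemma:restrict}(a) and \eqref{E:N}.
\end{proof}

\subsection{From many Schubert classes to three}\label{sec:three}
Let $\Omega_{\omega^1},\dots,\Omega_{\omega^h}\subset Y$ be Schubert varieties, each for its own ordering of the basis of $W$. Order the basis of $W^{\oplus h}$ by concatenating these $h$ orderings, and let $\bT$ act in the same way on each copy. Let $\hat\omega^k$ be obtained from $\omega^k$ by replacing each letter $j$ by $hj-k+1$. Set
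\begin{equation}\label{E:uvw}
\su=\hat\omega^1\cdots\hat\omega^h,\qquad
\sv=(\hat\omega^1)^\downarrow(\hat\omega^2\cdots\hat\omega^h)^\downarrow,\qquad
\sw=(\hat\omega^1)^\uparrow\cdots(\hat\omega^h)^\uparrow.
\end{equation}
These words index Schubert varieties in one flag manifold $\widehat Y$ of $W^{\oplus h}$. For $L$ as in Proposition \ref{prop:product}, let $\widehat L$ be the line bundle on $\widehat Y$ obtained by replacing each $G_j$ by $G_{hj}$.

\begin{prop}\label{prop:three}
In $\K_\bT(pt)$,
\[
\chi(Y,\ \cO_{\omega^1}\cdots\cO_{\omega^h}\cdot L)=\chi(\widehat Y,\ \cO_\su\cdot\cO_\sv\cdot\cO^\sw\cdot\widehat L).
\]
\end{prop}

\begin{proof}
Let $I=\{1,\dots,h\}$ index the copies of $W$. The component of the split flags through $x_\su$ is $Z=Y^h$. The varieties $\Omega_\su$, $\Omega^\sw$ and $\Omega_\sv$ are adapted to $Z$, with respective blocks
\[
1|2|\cdots|h,\qquad h|\cdots|2|1,\qquad 1\,|\,\{2,\dots,h\}.
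\]
The first two give opposite inequalities, which force a split flag to lie in $Z$. For $k\ge2$ we have $\mu_{1k}=2$, and all other $\mu_{xy}$ equal $1$. By Proposition \ref{prop:product}, the right hand side equals
\[
\chi\Bigl(Y^h,\ \widehat L\cdot(\cO_{\omega^1}\boxtimes\dots\boxtimes\cO_{\omega^h})\cdot\prod_{k\ge2}e_{1k}\Bigr).
\]
Here $\widehat L|_{Y^h}$ is the pull-back of $L$ from the first factor. By our choice of letters, $\cN_{1k}$ is the quotient of $\End W$ by the maps which send the first flag into the $k$th. It has rank $\dim Y$. The identity of $W$ defines a $\bT$-invariant section, whose zero scheme is the locus where these two flags agree. Hence $\prod_{k\ge2}e_{1k}$ is the class of the small diagonal, and the claim follows.
\end{proof}

This is in the spirit of Derksen and Weyman's embeddings of quiver problems into triple flag quivers \cite{DW}.

\section{Quantum K theory and hyperquot schemes}\label{sec:quot}

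\subsection{Definitions and notation}
Set $n_0=0$, $n_{r+1}=n$ and $d_0=d_{r+1}=0$. The Schubert varieties of $X$ are indexed by the words with $n_i-n_{i-1}$ letters equal to $i$, for $1\le i\le r+1$.

The stack $\overline{\mathcal M}_{0,s}(X,d)$ is smooth and irreducible \cite{FP,KP}. Let $M$ be the coarse space of its fibre over a general point $(p_1,\dots,p_s)\in\overline{\mathcal M}_{0,s}$. It is projective, it has finite quotient singularities, and it contains the space $\Mor_d$ of degree $d$ maps $\bP^1\to X$ as a dense open subset. For $\sigma_1,\dots,\sigma_s\in\K_T(X)$, define
\[
\langle\sigma_1,\dots,\sigma_s\rangle_d=\chi(M,\ \mathrm{ev}_1^*\sigma_1\cdots\mathrm{ev}_s^*\sigma_s).
\]
The cohomological invariants are defined by integration over $M$. The quantum K product of Givental and Lee \cite{Giv,Lee} is characterized by
\begin{equation}\label{E:star}
\sum_dq^d\langle\sigma_1\star\sigma_2,1,\sigma_3\rangle_d=\sum_dq^d\langle\sigma_1,\sigma_2,\sigma_3\rangle_d\quad\text{for all }\sigma_3.
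\end{equation}

The hyperquot scheme $Q=Q_d$ parametrizes flags of subsheaves
\[
\mathcal E_1\subset\dots\subset\mathcal E_r\subset\mathcal E_{r+1}=V\otimes\cO_{\bP^1},
\]
where $\mathcal E_i$ has rank $n_i$ and degree $-d_i$. It is a smooth irreducible projective variety of dimension $\dim X+\sum_id_i(n_{i+1}-n_{i-1})$, and it contains $\Mor_d$ as a dense open subset \cite{CF}. The fibre of $\mathcal E_i$ at $p\in\bP^1$ defines a vector bundle $E_{i,p}$ on $Q$. The maps $E_{i,p}\to E_{i+1,p}$ need not be injective on fibres, so evaluation at $p$ is only a rational map from $Q$ to $X$.

\subsection{Adding evaluation maps}
Let $\cS^k_\bullet$ be the tautological flag on the $k$th factor $X$ of $Q\times X^s$. Let $\cG_k$ be the kernel of the surjection
\[
\bigoplus_{i=1}^r\Hom(E_{i,p_k},V/\cS^k_i)\longrightarrow\bigoplus_{i=1}^{r-1}\Hom(E_{i,p_k},V/\cS^k_{i+1}),
\]
whose $i$th component sends $(\phi_1,\dots,\phi_r)$ to the difference of the maps induced by $\phi_i$ and $\phi_{i+1}$. It is a vector bundle of rank $\dim X$, and
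\begin{equation}\label{E:G}
[\cG_k]=\sum_{i=1}^r[\Hom(E_{i,p_k},\cS^k_{i+1}/\cS^k_i)].
\end{equation}
The natural maps $E_{i,p_k}\to V/\cS_i^k$ define an invariant section of $\cG=\bigoplus_k\cG_k$. Let $\widetilde Q\subset Q\times X^s$ be its zero scheme.

To describe $\widetilde Q$ locally, let $R=\bigoplus_{i=1}^r\Hom(\C^{n_i},\C^{n_{i+1}})$. Let $R_0\subset R$ be the subscheme on which all the composites $\C^{n_i}\to\C^n\to\C^n/\C^{n_i}$ vanish.

\begin{lemma}\label{lemma:R0}
The scheme $R_0$ is integral, of codimension $\dim X$, and has rational singularities. The chains of injective maps are dense in it.
\end{lemma}

\begin{proof}
Consider representations of the equioriented quiver
\[
\C^{n_1}\to\dots\to\C^{n_r}\to\C^n\to\C^n/\C^{n_1}\to\dots\to\C^n/\C^{n_r},
\]
and take the orbit closure of the one given by the standard inclusions and projections. Lakshmibai and Magyar \cite{LM} proved that an orbit closure for an equioriented type A quiver is isomorphic to an open subset of a Schubert variety. They also proved that its ideal is generated by the minors which bound the ranks of all composites.

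Where the last $r$ maps are surjective, our orbit closure is a homogeneous fibre bundle over the space of such surjections. Its fibre is the subscheme of $R$ defined by
\[
\rk(\C^{n_i}\to\C^n/\C^{n_j})\le\max(n_i-n_j,0).
\]
The conditions with $i=j$ define $R_0$. They imply the others scheme-theoretically, because modulo the ideal of $R_0$ the matrix in question has at most $\max(n_i-n_j,0)$ nonzero rows. So $R_0$ is integral and has rational singularities. Its nonempty open subset of injective chains is a fibre of the smooth map to $X$ which takes images. This gives the remaining claims.
\end{proof}

\begin{lemma}\label{lemma:Qtilde}
The scheme $\widetilde Q$ is integral, has rational singularities, and contains $\Mor_d$ as a dense open subset.
\end{lemma}

\begin{proof}
Let $F\to Q$ be the bundle of frames of all the $E_{i,p_k}$, for $1\le i\le r+1$ and $1\le k\le s$. A frame of $E_{r+1,p_k}=V$ determines a flag, so there is a smooth surjection $F\to Q\times X^s$. Writing the maps $E_{i,p_k}\to E_{i+1,p_k}$ as matrices gives a morphism $\varphi:F\to R^s$. The preimage of $\widetilde Q$ in $F$ is $\varphi^{-1}(R_0^s)$.

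We claim that $\varphi$ is smooth. Put $D=p_1+\dots+p_s$. At a point of $F$, consider the complex on $\bP^1$
\[
\partial:\ \cK^0=\bigoplus_{i=1}^{r+1}\mathcal End(\mathcal E_i)\longrightarrow\cK^1=\bigoplus_{i=1}^r\mathcal Hom(\mathcal E_i,\mathcal E_{i+1}),
\qquad (g_i)\mapsto(g_{i+1}\iota_i-\iota_ig_i),
\]
where the $\iota_i$ are the inclusions. First order deformations of the chain $\mathcal E_1\to\dots\to\mathcal E_{r+1}$, together with its frames along $D$, are classified by $\mathbb H^1(\cK^0(-D)\to\cK^1)$. Each comes from a tangent vector to $F$, because the trivial bundle $\mathcal E_{r+1}$ is rigid. The differential of $\varphi$ is induced by the restriction $\cK^1\to\cK^1|_D$. By the long exact sequence, its cokernel embeds in
\[
\mathbb H^2(\cK^\bullet(-D))=H^1\bigl(\bP^1,(\operatorname{coker}\partial)(-D)\bigr).
\]
At a point of $\bP^1$ where all $\iota_i$ are injective, $\partial$ is surjective: set $g_1=0$ and solve for $g_2,g_3,\dots$ in turn. Thus $\operatorname{coker}\partial$ is a torsion sheaf and its $H^1$ vanishes. This proves the claim.

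By Lemma \ref{lemma:R0}, $\widetilde Q$ is now reduced with rational singularities, and the locus where all maps $E_{i,p_k}\to E_{i+1,p_k}$ are injective is dense in it. This locus projects isomorphically onto an open subset of $Q$ which contains $\Mor_d$.
\end{proof}

\begin{prop}\label{prop:GW}
For $\sigma_1,\dots,\sigma_s\in\K_T(X)$,
\[
\langle\sigma_1,\dots,\sigma_s\rangle_d=\chi\bigl(Q\times X^s,\ e(\cG)\cdot(\sigma_1\boxtimes\dots\boxtimes\sigma_s)\bigr).
\]
\end{prop}

\begin{proof}
By Lemma \ref{lemma:Qtilde}, $\widetilde Q$ has codimension $s\dim X=\rk\cG$, so $[\cO_{\widetilde Q}]=e(\cG)$. Let $M'$ be a $T$-equivariant resolution of the closure of $\Mor_d$ in $M\times\widetilde Q$. It is a resolution of both $M$ and $\widetilde Q$, and the two induced maps $M'\to X^s$ agree. Since $M$ and $\widetilde Q$ have rational singularities, both sides equal the Euler characteristic of the pull-back of $\boxtimes_k\sigma_k$ to $M'$.
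\end{proof}

\subsection{Str\o mme's embedding}
Recall that $m=\max_id_i$. Set
\begin{align*}
A&=V\otimes H^0(\bP^1,\cO(m-1)), & a_i&=mn_i-d_i,\\
B&=V\otimes H^0(\bP^1,\cO(m)), & b_i&=(m+1)n_i-d_i,
\end{align*}
for $0\le i\le r+1$. Both sequences are weakly increasing. The torus $T$ acts through $V$.

Let $\Fl(A)$ and $\Fl(B)$ be the manifolds of flags $(A_i)$ and $(B_i)$ of dimensions $(a_i)$ and $(b_i)$. On their product, let $\cN_{AB}$ be the quotient of $\Hom(A,B)$ by the maps which send each $A_i$ into $B_i$. Multiplication by the two homogeneous coordinates of $\bP^1$ defines an invariant section of $\cN_{AB}^{\oplus2}$. The following is due to Str\o mme \cite{Str} for $r=1$; we recall the argument, which is the same for all $r$.

\begin{prop}\label{prop:stromme}
The zero scheme of this section is isomorphic to $Q$, and $[\cO_Q]=e(\cN_{AB})^2$. For every $p\in\bP^1$ we have $[E_{i,p}]=[B_i]-[A_i]$ in $\K_T(Q)$.
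\end{prop}

\begin{proof}
At a point of $Q$, all summands of $\mathcal E_i$ have degree at least $-m$. So $\mathcal E_i(m)$ is globally generated and $H^1(\mathcal E_i(m-1))=0$. The spaces $A_i=H^0(\mathcal E_i(m-1))$ and $B_i=H^0(\mathcal E_i(m))$ then define a point of the zero scheme.

Conversely, start from a point of the zero scheme. The Koszul sequence
\[
0\to A\otimes\cO(-1)\to B\otimes\cO\to V\otimes\cO(m)\to0
\]
restricts to inclusions of subbundles $A_i\otimes\cO(-1)\to B_i\otimes\cO$. Call the cokernels $\mathcal E_i(m)$. Then $\mathcal E_i$ has rank $n_i$ and degree $-d_i$. The induced map $\mathcal E_i(m)\to V\otimes\cO(m)$ is injective. Indeed, otherwise its image would have at most $(n_i-1)(m+1)<b_i$ independent sections, although its sections include $B_i$.

Both constructions work in families, and they are mutually inverse. By \eqref{E:N},
\[
\dim\Fl(A)+\dim\Fl(B)-2\rk\cN_{AB}=\dim X+\sum_id_i(n_{i+1}-n_{i-1})=\dim Q,
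\]
which gives the class of $\cO_Q$. The last claim follows by restricting the presentation of $\mathcal E_i(m)$ to $p$.
\end{proof}

\section{The `quantum = classical' formula}

In this section we prove Theorems \ref{thm:K} and \ref{thm:H}. By the last two propositions, $\cG$ is a difference of two bundles of the type $\cN_{xy}$. We choose five Schubert varieties whose product yields the corresponding ratio of Euler classes, up to a scalar.

\subsection{The data}\label{sec:data}
Let $C=C^1\oplus\dots\oplus C^s$, where each $C^k$ is a copy of $V$. Let $\C^*$ act on $C$ by the character $z^{-1}$, whose first Chern class we denote by $\zeta$, and trivially on $A$ and $B$. Then
\[
W=A\oplus B\oplus C^1\oplus\dots\oplus C^s
\]
is a $T\times\C^*$-module of dimension $n(2m+s+1)$. Fix ordered weight bases of $A$ and $B$, and use the standard basis of each $C^k$. Define weakly decreasing words $\alpha,\beta,\gamma$ by requiring, for $1\le i\le r+1$, that
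\begin{itemize}
\item $\alpha$ has $a_i-a_{i-1}$ letters equal to $3i$;
\item $\beta$ has $b_i-b_{i-1}$ letters equal to $3i-1$;
\item $\gamma$ has $n_i-n_{i-1}$ letters equal to $3i-2$.
\end{itemize}
Write $\gamma^s$ for the concatenation of $s$ copies of $\gamma$. Let $\bar u_k$ be obtained from $u_k$ by replacing each letter $i$ by $3i-2$. Consider the following five words, each with the indicated ordering of the summands of $W$:
\begin{equation}\label{E:five}
\begin{array}{l@{\qquad}l}
\omega^1=\alpha\,\beta\,\bar u_1\cdots\bar u_s & A\,|\,B\,|\,C^1|\cdots|\,C^s\\[2pt]
\omega^2=\alpha\,\beta\,\gamma^s & A\,|\,B\,|\,C^s|\cdots|\,C^1\\[2pt]
\omega^3=\beta\,(\gamma^s)^\downarrow\alpha & B\,|\,C\,|\,A\\[2pt]
\omega^4=(\gamma^s)^\downarrow\alpha\,\beta & C\,|\,A\,|\,B\\[2pt]
\omega^5=(\gamma^s)^\downarrow(\alpha\beta)^\downarrow & C\,|\,A\oplus B.
\end{array}
\end{equation}
They index Schubert varieties in one flag manifold $Y$ of $W$. Set
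\[
L=\bigotimes_{1\le j\le i\le r+1}\det\Hom(G_{3j-2},G_{3i})^{\otimes2}\otimes\det\Hom(G_{3j-2},G_{3i-1}),
\]
\[
\nu=s\sum_{i=1}^{r+1}n_i(b_i-b_{i-1}).
\]
The construction of \S\ref{sec:three}, with $h=5$, now produces the manifold $\widehat Y$ of flags in $\C^N=W^{\oplus5}$, the words $\su,\sv,\sw$ of \eqref{E:uvw}, and the line bundle $\widehat L$. Only $\su$ depends on $u_1,\dots,u_s$. We have $\epsilon_p=1$ exactly when the $p$th basis vector of $\C^N$ lies in a copy of $C$.

\subsection{Proof of Theorem \ref{thm:K}}
By Proposition \ref{prop:three}, the left hand side of the theorem equals $\chi(Y,\cO_{\omega^1}\cdots\cO_{\omega^5}\cdot L)$. Split $W$ into the summands $A,B,C^1,\dots,C^s$. The five Schubert varieties are adapted, with the blocks shown in \eqref{E:five}, to the component
\[
Z=\Fl(A)\times\Fl(B)\times X^s.
\]

We check that a split flag which satisfies the inequalities of Lemma \ref{lemma:restrict}(b) lies in $Z$. Each of $A$, $B$ and $C$ occurs as a first block. So the dimensions of $U_j\cap A$, $U_j\cap B$ and $U_j\cap C$ are at least their values on $Z$. They add up to $\dim U_j$, hence equality holds. The opposite orders of the $C^k$ in the first two rows then force equality for each $U_j\cap C^k$.

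Reading off the multiplicities from \eqref{E:five}, we find for all $k\ne l$:
\[
\mu_{AB}=3,\quad\mu_{BA}=1,\quad\mu_{AC^k}=2,\quad\mu_{C^kA}=3,\quad
\mu_{BC^k}=3,\quad\mu_{C^kB}=2,\quad\mu_{C^kC^l}=1.
\]
The product of the five classes $\xi_\omega$ is $\xi=\cO_{u_1}\boxtimes\dots\boxtimes\cO_{u_s}$. Write $\cN_{AC}=\bigoplus_k\cN_{AC^k}$ and $e_{AC}=e(\cN_{AC})$, and similarly for the other pairs. Proposition \ref{prop:product} gives
\begin{equation}\label{E:onZ}
\chi(Y,\ \cO_{\omega^1}\cdots\cO_{\omega^5}\cdot L)=\chi\bigl(Z,\ L\,\xi\,e_{AB}^2\,e_{AC}\,e_{CA}^2\,e_{BC}^2\,e_{CB}\bigr).
\end{equation}

Let $C_i=z^{-1}\bigoplus_k\cS_i^k$ be the induced flag in $C$. On $Z$ we have
\[
G_{3i}=A_i/A_{i-1},\qquad G_{3i-1}=B_i/B_{i-1},\qquad G_{3i-2}=C_i/C_{i-1}.
\]
In particular, $\cN_{AB}$ is the bundle from Proposition \ref{prop:stromme}. For $F=A$ or $F=B$, formula \eqref{E:N} reads
\[
[\cN_{FC}]=\sum_{i<j}[\Hom(F_i/F_{i-1},C_j/C_{j-1})],\quad
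[\cN_{CF}]=\sum_{j\le i}[\Hom(C_j/C_{j-1},F_i/F_{i-1})].
\]
It follows that $L|_Z=(\det\cN_{CA})^2\det\cN_{CB}$ and $\rk\cN_{CB}=\nu$. It also follows that $[\cN_{FC}]+[\cN_{CF}^*]$ is the class of the trivial bundle $\Hom(F,C)$. By \eqref{E:dual},
\begin{equation}\label{E:scalars}
\begin{split}
e_{AC}\,e_{CA}\det\cN_{CA}&=(-1)^{\rk\cN_{CA}}\,\lambda_{-z}(\End V)^{sm},\\
e_{BC}\,e_{CB}\det\cN_{CB}&=(-1)^\nu\,\lambda_{-z}(\End V)^{s(m+1)}.
\end{split}
\end{equation}

By Proposition \ref{prop:stromme}, the factor $e_{AB}^2$ restricts the Euler characteristic in \eqref{E:onZ} to $Q\times X^s$. There, the same proposition and \eqref{E:G} give
\[
[\cN_{BC}]-[\cN_{AC}]=\sum_{i=1}^r([B_i^*]-[A_i^*])\cdot[C_{i+1}/C_i]=z^{-1}[\cG],
\]
so that $e_{BC}=e_{AC}\cdot\lambda_{-z}(\cG^*)$. Substitute this for one of the two factors $e_{BC}$. The right hand side of \eqref{E:onZ} becomes
\[
\chi\Bigl(Q\times X^s,\ (e_{AC}\,e_{CA}\det\cN_{CA})^2\,(e_{BC}\,e_{CB}\det\cN_{CB})\,\lambda_{-z}(\cG^*)\,\xi\Bigr).
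\]
By \eqref{E:scalars}, this equals $(-1)^\nu\lambda_{-z}(\End V)^{s(3m+1)}P(z)$, where
\[
P(z)=\chi\bigl(Q\times X^s,\ \lambda_{-z}(\cG^*)\cdot\xi\bigr)\in\K_T(pt)[z].
\]
Finally, $P(1)=\langle\cO_{u_1},\dots,\cO_{u_s}\rangle_d$ by Proposition \ref{prop:GW}.\qed

\subsection{Proof of Theorem \ref{thm:H}}
The results of \S\ref{sec:flags} and \S\ref{sec:quot} hold in equivariant cohomology, with the same proofs. One replaces structure sheaves by fundamental classes, $\chi$ by integration, $e$ by the top Chern class, and $L$ by $1$. Formula \eqref{E:dual} becomes $e(F)=(-1)^{\rk F}e(F^*)$, so the determinants disappear from \eqref{E:scalars}. The previous proof then shows that
\[
\int_{\widehat Y}[\Omega_\su]\cdot[\Omega_\sv]\cdot[\Omega^\sw]=(-1)^\nu\prod_{i,j}(\zeta+t_i-t_j)^{s(3m+1)}\,p(\zeta),
\]
where
\[
p(\zeta)=\int_{Q\times X^s}c_{top}(z^{-1}\cG)\cdot[Q\times\Omega_{u_1}\times\dots\times\Omega_{u_s}].
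\]
The left hand side is the restriction of $c_{\su,\sv}^\sw$, because Schubert classes and opposite Schubert classes are dual bases. Proposition \ref{prop:GW} identifies $p(0)$ with the equivariant Gromov--Witten invariant. If the codimensions add up to $\dim Q$, then $p$ is a homogeneous polynomial of degree zero in $t_1,\dots,t_n,\zeta$, hence a constant. Setting $t_i=0$ and $\zeta=1$ gives \eqref{E:01}.\qed

\section{Schur bundles and Wilson line operators}

We use two results of Kapranov \cite{Kap}. Let $\pi$ be a Grassmann bundle with tautological subbundle $\cS$ of rank $k$ and quotient bundle $\mathcal Q$ of rank $l$. For partitions $\lambda,\mu$ in the $k\times l$ rectangle, with $\mu'$ the transpose of $\mu$,
\begin{equation}\label{E:kap}
\pi_*[\fS_\lambda(\cS)\otimes\fS_{\mu'}(\mathcal Q^*)]=(-1)^{|\lambda|}\delta_{\lambda,\mu}.
\end{equation}
Moreover, the classes $\fS_\lambda(\cS)$, for admissible $\lambda$, form a $\K_T(pt)$-basis of $\K_T(X)$.

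\begin{proof}[Proof of Theorem \ref{thm:schur}]
Let $E$ be a bundle of rank $k$ on the base of $\pi$. The Cauchy formula gives
\[
e(\Hom(E,\mathcal Q))=\sum_{\mu\subset k\times l}(-1)^{|\mu|}\,\fS_\mu(E)\cdot\fS_{\mu'}(\mathcal Q^*).
\]
By \eqref{E:kap}, it follows that $\pi_*\bigl(e(\Hom(E,\mathcal Q))\cdot\fS_\lambda(\cS)\bigr)=\fS_\lambda(E)$.

The projection $Q\times X\to Q$ is a tower of Grassmann bundles, obtained by forgetting $\cS_1,\cS_2,\dots,\cS_r$ in this order. Apply the last identity at each stage, using \eqref{E:G}. We find that $e(\cG_k)\cdot\fS_\lambda(\cS^k)$ pushes forward to $\bigotimes_i\fS_{\lambda^i}(E_{i,p_k})$. This class does not depend on the point $p_k$, by Proposition \ref{prop:stromme}. The first claim now follows from Proposition \ref{prop:GW}.

For the second claim, expand $\fS_\lambda\cdot\fS_\mu$ by the Littlewood--Richardson rule for the group $\prod_i\mathrm{GL}_{n_i}$. The hypothesis ensures that every term is admissible. The same expansion is valid for $\cS$ and for $E$, so the first claim yields
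\[
\langle\fS_\lambda(\cS),\fS_\mu(\cS),\sigma\rangle_d=\langle\fS_\lambda(\cS)\cdot\fS_\mu(\cS),1,\sigma\rangle_d
\]
for all $d$ and all $\sigma$ in Kapranov's basis. We conclude by \eqref{E:star}.
\end{proof}

\section{Example: the projective line}

To illustrate the conventions, take $X=\bP^1$, $d=1$ and $s=3$. Let $u_1=u_2=u_3=12$, the word of a point. Then $m=1$, $\alpha=66$, $\beta=5552$ and $\gamma=41$. The five words are
\begin{gather*}
66\,5552\,14\,14\,14,\qquad 66\,5552\,41\,41\,41,\qquad 5552\,444111\,66,\\
444111\,66\,5552,\qquad 444111\,665552.
\end{gather*}
The codimension of $\Omega_\omega$ is the number of pairs $p<p'$ with $\omega_p<\omega_{p'}$. Here the codimensions are $9,6,23,33,33$, and $\dim Y=56$. The integral of the product of the five classes therefore has degree $48$, which agrees with $n^2s(3m+1)$.

We have $Q=\bP(B)=\bP^3$ and $\nu=21$. If $H$ is the hyperplane class, then at $t_1=t_2=0$,
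\[
p(\zeta)=\int_{\bP^3}(H+\zeta)^3=1.
\]
Thus the structure constant $c_{\su,\sv}^\sw$, for a manifold of flags in $\C^{60}$, restricts to $-\zeta^{48}$. Formula \eqref{E:01} recovers the unique automorphism of $\bP^1$ with three prescribed distinct values.

\begin{thebibliography}{GMSZ25}

\bibitem[BS98]{BS} N.~Bergeron and F.~Sottile, \emph{Schubert polynomials, the Bruhat order, and the geometry of flag manifolds}, Duke Math. J. 95 (1998).

\bibitem[Ber97]{Ber} A.~Bertram, \emph{Quantum Schubert calculus}, Adv. Math. 128 (1997).

\bibitem[BK05]{BK} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.

\bibitem[BKT03]{BKT} A.~Buch, A.~Kresch and H.~Tamvakis, \emph{Gromov--Witten invariants on Grassmannians}, J. Amer. Math. Soc. 16 (2003).

\bibitem[BM11]{BM} A.~Buch and L.~Mihalcea, \emph{Quantum K-theory of Grassmannians}, Duke Math. J. 156 (2011).

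\bibitem[CP11]{CP} P.-E.~Chaput and N.~Perrin, \emph{Rationality of some Gromov--Witten varieties and application to quantum K-theory}, Commun. Contemp. Math. 13 (2011).

\bibitem[CG97]{CG} N.~Chriss and V.~Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

\bibitem[CF99]{CF} I.~Ciocan-Fontanine, \emph{On quantum cohomology rings of partial flag varieties}, Duke Math. J. 98 (1999).

\bibitem[CGK+26]{CGK} C.~Closset, W.~Gu, O.~Khlaif, E.~Sharpe, H.~Zhang and H.~Zou, \emph{Schubert line defects in 3d GLSMs, part II: Partial flag manifolds and parabolic quantum polynomials}, arXiv:2601.18881.

\bibitem[Cos10]{Cos} I.~Coskun, \emph{The quantum cohomology of flag varieties and the periodicity of the Schubert structure constants}, Math. Ann. 346 (2010).

\bibitem[DW11]{DW} H.~Derksen and J.~Weyman, \emph{The combinatorics of quiver representations}, Ann. Inst. Fourier 61 (2011).

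\bibitem[DKZ26]{DKZ} Z.~Duan, O.~Khlaif and H.~Zou, \emph{On the Schubert calculus of the quantum K-theory for partial flag manifolds: a 3d A-model perspective}, arXiv:2606.15261.

\bibitem[FP97]{FP} W.~Fulton and R.~Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Proc. Sympos. Pure Math. 62, Part 2 (1997).

\bibitem[Giv00]{Giv} A.~Givental, \emph{On the WDVV equation in quantum K-theory}, Michigan Math. J. 48 (2000).

\bibitem[Gra01]{Gra} W.~Graham, \emph{Positivity in equivariant Schubert calculus}, Duke Math. J. 109 (2001).

\bibitem[GMSZ25]{GMSZ} W.~Gu, L.~Mihalcea, E.~Sharpe and H.~Zou, \emph{Quantum K theory of Grassmannians, Wilson line operators and Schur bundles}, Forum Math. Sigma 13 (2025), e140; arXiv:2208.01091.

\bibitem[HL15]{HL} Y.~Huang and C.~Li, \emph{On equivariant quantum Schubert calculus for $G/P$}, J. Algebra 441 (2015).

\bibitem[Kap88]{Kap} M.~Kapranov, \emph{On the derived categories of coherent sheaves on some homogeneous spaces}, Invent. Math. 92 (1988).

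\bibitem[Kat25]{Kato} S.~Kato, \emph{Loop structure on equivariant K-theory of semi-infinite flag manifolds}, Ann. of Math. 202 (2025).

\bibitem[KP01]{KP} B.~Kim and R.~Pandharipande, \emph{The connectedness of the moduli space of maps to homogeneous spaces}, in Symplectic geometry and mirror symmetry, World Scientific, 2001.

\bibitem[KMS06]{KMS} A.~Knutson, E.~Miller and M.~Shimozono, \emph{Four positive formulae for type A quiver polynomials}, Invent. Math. 166 (2006).

\bibitem[LM98]{LM} V.~Lakshmibai and P.~Magyar, \emph{Degeneracy schemes, quiver schemes, and Schubert varieties}, Int. Math. Res. Not. (1998).

\bibitem[Lam26]{Lam} T.~Lam, \emph{A combinatorial rule for Schubert multiplication}, arXiv:2612.22673.

\bibitem[LS10]{LS} T.~Lam and M.~Shimozono, \emph{Quantum cohomology of $G/P$ and homology of affine Grassmannian}, Acta Math. 204 (2010).

\bibitem[Lee04]{Lee} Y.-P.~Lee, \emph{Quantum K-theory, I: Foundations}, Duke Math. J. 121 (2004).

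\bibitem[LL12]{LL} N.~C.~Leung and C.~Li, \emph{Classical aspects of quantum cohomology of generalized flag varieties}, Int. Math. Res. Not. (2012).

\bibitem[Sam26]{Sam} M.~Samuel, \emph{Triple quantum Schubert calculus}, arXiv:2610.31533.

\bibitem[SZ24]{SZ} S.~Sinha and M.~Zhang, \emph{Quantum K-invariants via Quot schemes I, II}, preprints, 2024.

\bibitem[Str87]{Str} S.~A.~Str\o mme, \emph{On parametrized rational curves in Grassmann varieties}, Lecture Notes in Math. 1266, Springer, 1987.

\bibitem[Tho92]{Tho} R.~Thomason, \emph{Une formule de Lefschetz en K-th\'eorie \'equivariante alg\'ebrique}, Duke Math. J. 68 (1992).

\end{thebibliography}
\end{document}
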